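\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bw}{\bar w}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Min}{Min}

\begin{document}
\title[Singular sets in unstable free boundary problems]{The singular sets of minimizers in the unstable obstacle and composite membrane problems}
\author{Claude}
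\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal dimension bound for the singular set of the free boundary, for minimizers of the unstable obstacle problem in $\dR^n$, $n\ge3$. The singular set has Minkowski dimension at most $n-3$, and this value is attained. The same bound holds for optimal composite membranes, and these can be singular in $\dR^3$. The proof is a quantitative stratification of the difference between a minimizer and a planar cross solution. It rests on estimates for a degenerate equation along the spine of the cross and on an almost monotonicity formula for the difference.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper answers two questions about free boundaries of unstable type: in which dimension minimizers first develop singularities, and how large their singular set can be. We begin with the two variational problems and with what is known about them.

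\subsection{Background and setup}

The \emph{unstable obstacle problem}, which comes from solid combustion, concerns the functional and the equation
\begin{equation}\label{e:J}
J(v)=\int \big(|\nabla v|^2-2v^+\big),\qquad \Delta v=-\chi_{\{v>0\}}.
\end{equation}
In the \emph{composite membrane problem} one is given a bounded Lipschitz domain $\Omega\subset\dR^n$ and numbers $\beta>0$ and $0<A<|\Omega|$. One minimizes the first Dirichlet eigenvalue of $-\Delta+\beta\chi_D$ among the sets $D\subset\Omega$ of measure $A$. This includes the problem of building a body of least fundamental frequency from two materials. Chanillo, Grieser, Imai, Kurata and Ohnishi \cite{CGIKO} proved that optimal sets exist. They also proved that, up to a null set, each one is a sublevel set $D=\{u\le\vartheta\}$ of its positive eigenfunction, and they asked about the regularity of $\p D$.

In both problems the free boundary lies in the zero set of a $C^1$ function $v$; in the second one $v=u-\vartheta$. The zero set is a real analytic hypersurface \cite{CGK,MW} away from the \emph{singular set}
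\[
\Sigma(v)\equiv\{v=0\}\cap\{\nabla v=0\}.
\]
In the plane, minimizers have no singular points. This is due to Monneau and Weiss \cite{MW} for \eqref{e:J}. For membranes it is due to Chanillo, Kenig and To \cite{CKT}, after the work in \cite{Blank,Sh,CK}. In higher dimensions, Monneau and Weiss proved $\dim_{\mathcal H}\Sigma\le n-2$ for all nondegenerate solutions of \eqref{e:J}. For solutions this is optimal, because of the cross-shaped singularity of Andersson and Weiss \cite{AW}, which behaves like $x_1x_2\log(1/|x|)$. Singular solutions were then analyzed in depth by Andersson, Shahgholian and Weiss \cite{ASW1,ASW2}. To our knowledge, no dimension bound below $n-2$ was known for minimizers when $n\ge3$, and no singular minimizer was known.

Since the planar cross is unstable, one would like to gain a dimension by Federer's reduction. This fails because of the logarithm. At a point of superquadratic growth, the blow-up limits are harmonic polynomials, and they retain no trace of minimality. In particular, the limit $x_1x_2$ leads to no contradiction.

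Our approach follows the way Jiang, Sire and Zhang \cite{JSZ} treat singular sets of nonlocal equations. They pass to the degenerate operator $\Div(\varrho^{\mathfrak a}\nabla\,\cdot\,)$ of Caffarelli and Silvestre \cite{CS}, with $|\mathfrak a|<1$, and prove an almost monotonicity formula centered on $\{\varrho=0\}$. They then run the quantitative stratification of Cheeger, Naber and Valtorta \cite{CN,CNV} along that set. We do the same for the difference between a minimizer and a cross. Here $\varrho$ is the distance to the spine of the cross, and the exponent is the endpoint $\mathfrak a=1$.

The following class contains both kinds of minimizers; see Lemma \ref{l:class}.

\begin{definition}
Let $\Lambda\ge1$ and $\alpha\in(0,1]$. A function $v\in H^1(B_2)$ belongs to $\cP(\Lambda,\alpha)$ if $|v|\le\Lambda$,
\begin{equation}\label{e:eq}
\Delta v=-a\chi_{\{v>0\}}+b,\qquad \|a\|_{C^{0,\alpha}},\ \|b\|_{C^{0,\alpha}}\le\Lambda,\qquad a\ge\Lambda^{-1},
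\end{equation}
and
\begin{equation}\label{e:M}
\int a\,(|\varphi|-|v|)^+\le\int|\nabla\varphi|^2+\Lambda r^{n+2+\alpha}
\end{equation}
for every Lipschitz function $\varphi$ which is supported in a ball $B_r(p)\subset B_2$ and satisfies $|\varphi|\le r^2$.
\end{definition}

\subsection{Main results}

We write $T_r(E)$ for the $r$-neighborhood of a set $E$.

\begin{theorem}[Minkowski-type estimate]\label{t:main}
Let $n\ge3$. For every $\epsilon>0$ there is $C=C(n,\Lambda,\alpha,\epsilon)$ such that every $v\in\cP(\Lambda,\alpha)$ satisfies
\[
\Vol\big(T_r(\Sigma(v)\cap B_1)\big)\le C\,r^{3-\epsilon},\qquad 0<r<1.
\]
In particular, $\dim_{\Min}(\Sigma(v)\cap B_1)\le n-3$.
\end{theorem}

\begin{corollary}[Partial regularity]\label{c:main}
Let $n\ge3$. The free boundary of a minimizer of $J$, and that of an optimal composite membrane, is a real analytic hypersurface outside a closed set of Hausdorff dimension at most $n-3$.
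\end{corollary}

The next theorem shows that the critical dimension of both problems is three.

\begin{theorem}[Singular minimizers]\label{t:examples}\
\begin{enumerate}
\item For every $n\ge3$ there is a function $v$ in $B_1\subset\dR^n$ which is the unique minimizer of $J$ for its boundary values, and for which $\Sigma(v)=(\{0\}\times\dR^{n-3})\cap B_1$.
\item There is a smooth bounded domain $\Omega\subset\dR^3$ with the following property. For every small $\beta>0$ there is a volume $A$ for which the optimal set is unique and its free boundary has a singular point.
\end{enumerate}
In both cases the free boundary has the shape of a double cone in the three variables transverse to the singular set.
\end{theorem}

\begin{remark}
The abstract of \cite{MW} announces the regularity of minimizers without naming a dimension. Later accounts, such as \cite{ASW1}, record it as a planar result. By Theorem \ref{t:examples}, this restriction is necessary.
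\end{remark}

\begin{remark}
We do not prove that $\mathcal H^{n-3}(\Sigma)$ is locally finite, or that singular points are isolated when $n=3$.
\end{remark}

\subsection{Outline of the proof and organization of the paper}

Suppose that at some scale the singular points effectively span an $(n-2)$-plane. If the quadratic rescaling $u$ of $v$ is bounded, then Weiss' monotonicity formula and \eqref{e:M} show that this is rare. Otherwise $u$ is within bounded distance of an exact planar cross $Z\approx\tau x_1x_2$ with $\tau$ large, and we study $U=u-Z$. The idea of subtracting a model solution and blowing up again comes from the work of Figalli and Serra \cite{FS} on the classical obstacle problem.

The angular mean of $U$ around the spine solves a degenerate equation with weight $\varrho$. In the variable $s=-\log\varrho$, the free boundary acts on it as a potential $k^2\sim1/\tau$. This potential is present on an interval whose length grows as $U$ gets smaller, and a resonance occurs when the length reaches $\pi/(2k)$. This singles out a size $\delta=\sqrt\tau\,e^{-\pi/k}$. We prove that minimality forces $U$ to have size at least $c\delta$, and that $U$ is almost harmonic if it is much larger than $\delta$. It is essential that the same $\delta$ appears in both statements. Together they show that, on average, the size of $U$ changes subexponentially from scale to scale.

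At size $\delta$ the limits of $U$ need not be harmonic across the spine. Formally they are extensions for the logarithmic Laplacian, as in \cite{CHW}. We never identify these limits. Instead we prove an almost monotonicity formula for $U$ which is valid at all sizes. It makes $U$ almost homogeneous at most scales, and cone-splitting then gains the missing dimension.

Section \ref{s:prelim} contains the preliminaries. Section \ref{s:cross} is the analysis near a cross. Theorem \ref{t:main} is proved in Section \ref{s:strat}, and Theorem \ref{t:examples} in Section \ref{s:examples}.

\medskip
{\bf Notations and conventions.}
\begin{itemize}
\item The constants $c,C>0$ depend only on $n,\Lambda,\alpha$, unless more is indicated.
\item $F_t(y)\equiv e^{2t}F(e^{-t}y)$ and $SF\equiv y\cdot\nabla F-2F$, so that $\p_tF_t=-SF_t$.
\item $\Pi$ is the orthogonal projection in $L^2(\p B_1)$ onto the harmonic quadratic forms.
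\item For $p\in\Sigma(v)\cap B_1$ and $t\ge2$, we set $v_{p,t}\equiv(v(p+\cdot))_t$ and $Q_{p,t}\equiv\Pi v_{p,t}$.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

\subsection{The minimality inequality}

The next lemma reduces Corollary \ref{c:main} to Theorem \ref{t:main}.

\begin{lemma}\label{l:class}
Let $n\ge3$. Let $v$ be a minimizer of $J$, or let $v=u-\vartheta$ for an optimal composite membrane. Near each zero of $v$, a rescaling of $v$ belongs to $\cP(\Lambda,1)$ for some $\Lambda$.
\end{lemma}

\begin{proof}
We have $(v+\varphi)^++(v-\varphi)^+-2v^+=(|\varphi|-|v|)^+$. For a minimizer of $J$, the inequality $J(v+\varphi)+J(v-\varphi)\ge2J(v)$ therefore gives \eqref{e:M} with $a=1$ and no error term. Letting $\varphi\to0$ shows that $\{v=0\}$ is null. The first variation then gives \eqref{e:eq}.

For a membrane with eigenvalue $\lambda$, \eqref{e:eq} holds with $a=\beta u$ and $b=(\beta-\lambda)u$. Put $E_D(w)=\int|\nabla w|^2+(\beta\chi_D-\lambda)w^2$. If $|D'|=|D|$ and $w=u+\varphi$, then
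\begin{equation}\label{e:ED}
E_{D'}(w)=E_D(\varphi)+\beta\int(\chi_{D'}-\chi_D)(w^2-\vartheta^2),
\end{equation}
and the left side is nonnegative by optimality.

It suffices to prove \eqref{e:M} for small $r$. Take $D'=\{w\le\vartheta\}$ inside $B_r(p)$. The function $u$ is locally Lipschitz and takes values on both sides of $\vartheta$. Hence $\{0<v<h\}$ and $\{-h<v<0\}$ have measure at least $c(u)h$ for small $h$. We can thus restore the volume outside $B_r(p)$, within $\{|v|\le C(u)r^n\}$, at a cost $O(r^{2n})$ in \eqref{e:ED}. Inside $B_r(p)$, on the set where $D'$ and $D$ differ, the last integrand equals $-|v+\varphi|(2u+O(r^2))$. Adding the inequalities for $\varphi$ and $-\varphi$ gives \eqref{e:M} with error $O(r^{n+4}+r^{2n})=O(r^{n+3})$.
\end{proof}

\subsection{Quadratic approximation and Weiss' formula}

The results of this subsection are known in substance; see \cite{MW,ASW1}.

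\begin{lemma}\label{l:quad}
Suppose $|F|+|\Delta F|\le M$ in $B_1$ and $F(0)=|\nabla F(0)|=0$. Then for $t\ge2$,
\[
\|F_t-\Pi F_t\|_{C^{1,1/2}(B_3)}+\|SF_t\|_{C^{0,1/2}(B_3)}\le CM,\qquad|\Pi F_t|\le CMt .
\]
\end{lemma}

\begin{proof}
The Hessian of $F$ is bounded in $\mathrm{BMO}(B_{1/2})$. By the inequalities of John--Nirenberg and Morrey, $F_t$ is within $CM$ of a quadratic polynomial in $C^{1,1/2}(B_3)$. The affine part and the Laplacian of this polynomial are $O(M)$, so it may be replaced by $\Pi F_t$. The remaining bounds follow from $S\Pi F_t=0$ and $\p_tF_t=-SF_t$.
\end{proof}

For a harmonic quadratic form $Y$, Green's formula reads
\begin{equation}\label{e:green}
\int_{\p B_\rho}Y\,SF=\rho\int_{B_\rho}Y\,\Delta F.
\end{equation}

\begin{lemma}\label{l:weiss}
Let $v\in\cP(\Lambda,\alpha)$ and $p\in\Sigma(v)\cap B_1$. If $|Q_{p,t^*}|\le\tau_0$ for an integer $t^*\ge2$ and some $\tau_0\ge1$, then
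\[
\max_{2\le t\le t^*}|Q_{p,t}|+\sum_{t=2}^{t^*}\int_{B_1}(Sv_{p,t})^2\le C_0\tau_0,\qquad C_0=C_0(n,\Lambda,\alpha).
\]
\end{lemma}

\begin{proof}
With $u=v_{p,t}$, let
\[
W(t)=\int_{B_1}\big(|\nabla u|^2-2a(p)u^++2b(p)u\big)-2\int_{\p B_1}u^2 .
\]
Since $Su$ is bounded, integration by parts gives $W'=-2\int_{\p B_1}(Su)^2+O(e^{-\alpha t})$. Adding a harmonic quadratic form to $u$ changes only the term containing $u^+$. Hence $W=-2a(p)\int_{B_1}Q_{p,t}^++O(1)$ by Lemma \ref{l:quad}. Both bounds follow.
\end{proof}

\subsection{Cross solutions}

The construction below is that of Andersson and Weiss \cite{AW}.

\begin{lemma}\label{l:cross}
Let $\Lambda^{-1}\le a_0\le\Lambda$ and $|b_0|\le\Lambda$. There is a family $Z^\tau$, $\tau\ge\tau_1(\Lambda)$, of solutions of $\Delta Z=-a_0\chi_{\{Z>0\}}+b_0$ in the disc $\{|x|<3\}\subset\dR^2$ with the following properties.
\begin{enumerate}
\item For $s\ge0$ we have $(Z^\tau)_s=Z^{\tau_s}$, where $\tau\le\tau_s\le\tau+Cs$.
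\item $\|Z^\tau-\tau x_1x_2\|_{C^1}\le C$. On the circle $|x|=e^{-s}\le 1$ we have $|\nabla^j(Z^\tau-\tau_sx_1x_2)|\le C|x|^{2-j}$ for $j=0,1,2$.
\item As $\tau\to\infty$, $\p_\tau Z^\tau\to x_1x_2$ uniformly in $|x|\le2$ and in $(a_0,b_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the unit disc we look for $Z=Mx_1x_2+w-w(0)$, where $w$ vanishes on the boundary and is invariant under $x\mapsto-x$ and $x_1\leftrightarrow x_2$. Smooth the Heaviside function, apply Schauder's fixed point theorem, and pass to the limit. This gives $\Delta Z=-a_0h+b_0$ with $\chi_{\{Z>0\}}\le h\le\chi_{\{Z\ge0\}}$.

By symmetry $\Pi Z_t=\tau(t)x_1x_2$. Lemma \ref{l:quad}, applied to $w-w(0)$, gives $Z_t=\tau(t)x_1x_2+O(1)$ in $C^{1,1/2}$ and $\tau(2)=M+O(1)$, uniformly in $M$. By \eqref{e:green},
\[
\tau'(t)\int_{\p B_1}(x_1x_2)^2=a_0\int_{B_1}x_1x_2\,h(e^{-t}x)\,dx=a_0\int_{B_1}(x_1x_2)^++O(1/\tau(t)).
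\]
For large $M$ it follows that $c\le\tau'\le C$ for all $t\ge2$. Then $\nabla Z_2\neq0$ off the origin, so $\{Z_2=0\}$ is null and $Z_2$ solves the equation. We set $Z^{\tau(t)}=Z_t$.

In the annulus $1/4<|x|<3$, the zero set of $Z^\tau$ consists of four uniformly $C^{1,1/2}$ arcs. The Newtonian potential of a $C^{1,1/2}$ domain has bounded second derivatives \cite{BC}. This completes the proof of (1) and (2).

Finally, $|SZ^\tau|\le C|x|^2$ on discs which exhaust $\dR^2$ as $\tau\to\infty$. Also $\Delta SZ^\tau=x\cdot\nabla\Delta Z^\tau\to0$ in distributions. So every limit of $SZ^\tau$ is a harmonic quadratic form, and $SZ^\tau-\Pi SZ^\tau\to0$. Since $\p_\tau Z^\tau=-SZ^\tau/\tau'$ and $\Pi\p_\tau Z^\tau=x_1x_2$, we obtain (3).
\end{proof}

\section{Solutions near a cross}\label{s:cross}

In this section we fix $v\in\cP(\Lambda,\alpha)$, $p\in\Sigma(v)\cap B_1$ and $t\ge2$. We put $u=v_{p,t}$, $a_0=a(p)$ and $b_0=b(p)$.

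\begin{definition}
A \emph{cross} at $p$ is a function $Z(y)=Z^\tau(x)$, where $y=(x,z)\in\dR^2\times\dR^{n-2}$ are orthonormal coordinates. Its \emph{amplitude} is $\tau$ and its \emph{spine} is $V=\{x=0\}$. With $U=u-Z$, its \emph{excess} is $N=N_0$, where
\[
N_j\equiv\Big(\int_{B_1}U_j^2+|\nabla_zU_j|^2\Big)^{1/2},\qquad j\ge0 .
\]
The cross is \emph{admissible} for $(p,t)$ if $\tau\le C_1t$.
\end{definition}

Here $C_1=C_1(n,\Lambda,\alpha)$ is a large constant, chosen in Lemma \ref{l:mod}. We take it larger than the constant in Lemma \ref{l:cross}(1), so that $Z_j$ is admissible for $(p,t+j)$. By scaling, $N_{j+i}\le e^{Ci}N_j$.

\emph{Throughout this section $Z$ is admissible and $\tau$ is sufficiently large.} Let
\[
g=a_0(\chi_{\{u>0\}}-\chi_{\{Z>0\}}),\qquad\text{so that}\qquad 0\le ug\le Ug .
\]
By \eqref{e:eq} and \eqref{e:M}, with $\omega=Ce^{-\alpha t}\le e^{-c\tau}$,
\begin{equation}\label{e:resc}
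|\Delta U+g|\le\omega\ \text{ in }B_1,\qquad a_0\int(|\varphi|-|u|)^+\le\int|\nabla\varphi|^2+\omega
\end{equation}
for all Lipschitz $\varphi$ supported in $B_1$ with $|\varphi|\le1$. Three numbers govern the analysis:
\begin{equation}\label{e:k}
k\equiv\Big(\frac{2a_0}{\pi\tau}\Big)^{1/2},\qquad L_*\equiv\frac{\pi}{2k},\qquad\delta\equiv\sqrt\tau\,e^{-2L_*}.
\end{equation}

\subsection{The degenerate equation along the spine}

Write $x=e^{-s}(\cos\theta,\sin\theta)$. Then
\[
dy=e^{-2s}\,ds\,d\theta\,dz,\qquad|\nabla F|^2dy=\big((\p_sF)^2+(\p_\theta F)^2+e^{-2s}|\nabla_zF|^2\big)\,ds\,d\theta\,dz.
\]
A bar denotes the mean in $\theta$. We write $|\cdot|_z$ for the norm of $L^2(dz)$ and $\|\cdot\|$ for that of $L^2(ds\,dz)$.

Let $\cC_\rho=\{|x|<\rho,\ |z|<\rho\}$. Fix a cutoff $\eta=\eta_1(|x|)\eta_2(z)$ which is supported in $\cC_{3/5}$, with $\eta_1=1$ for $|x|\le1/2$ and $\eta_2=1$ for $|z|\le 1/2$. Set
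\[
w=\eta U,\qquad q=\int_0^{2\pi}|\p_\theta w|\,d\theta,\qquad m=|\bw|+q,\qquad\gamma=e^{-2s}\,\overline{\eta|g|}.
\]

\begin{lemma}\label{l:source}
Where $\eta>0$, let $\mu=me^{2s}/(\eta\tau)$. Then
\begin{equation}\label{e:sharp}
\gamma\le k^2m\big(1+C\tau^{-1}+C\mu\,\chi_{\{\mu\le2\}}\big).
\end{equation}
Moreover $\gamma\le C\min(k^2m,e^{-2s})$ and $e^{-2s}\,\overline{|g|}\le Ck^2\sup_\theta|U|$.
\end{lemma}

\begin{proof}
Fix $(s,z)$. Where $g\ne0$ we have $-\sup_\theta U^+\le Z\le\sup_\theta U^-$. This interval contains $0$ and has length at most $m/\eta=\mu\tau e^{-2s}$.

If $\mu\le1/10$, then by Lemma \ref{l:cross}(2) its preimage on the circle consists of four arcs. On these arcs $|\p_\theta Z|\ge\tau e^{-2s}(1-C\mu-C/\tau)$ and $|\p_\theta Z|\ge\tau e^{-2s}/2$. So the preimage has angular measure at most $4\mu(1+C/\tau+C\mu)$. For $1/10\le\mu\le2$ this bound is trivial, and for $\mu>2$ we have $2\pi\le4\mu$. Multiplying by $a_0\eta e^{-2s}/(2\pi)$ gives \eqref{e:sharp}. The same argument with the length $2\sup_\theta|U|$ gives the last bound.
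\end{proof}

Since $\sup_\theta|F-\bar F|\le\int|\p_\theta F|\,d\theta$, every $F\in H^1(\dR^n)$ satisfies
\begin{equation}\label{e:dual}
\Big|\int\eta g\,(F-\bar F)\,dy\Big|\le C\|\gamma\|\,\|\nabla(F-\bar F)\|_{L^2}.
\end{equation}

The excess does not contain $\nabla_xU$. The next proposition recovers this derivative, with a loss which is small compared with $\tau$.

\begin{proposition}[Energy estimate]\label{p:neck}
Let $N'=N+e^{-3L_*}$. Then
\begin{gather}
\int_{\cC_{3/5}}|x|^2\big(|\nabla U|^2+Ug\big)\le CN'^2,\label{e:A1}\\
\|q\|\le CN',\qquad|\bw(s,\cdot)|_z\le C(1+s)N',\label{e:A2}\\
\int_{\cC_{1/2}}\big(|\nabla U|^2+Ug\big)\le C\sqrt\tau\,N'^2,\qquad\int_{\cC_{1/2}}|x|\,|\Delta U|\le C\tau^{-1}N'.\label{e:A3}
\end{gather}
\end{proposition}

\begin{proof}
Note that $\omega\le N'/\tau$. Let $\zeta$ be $|x|$ times a $\theta$-independent cutoff which equals $1$ on $\cC_{3/5}$ and is supported in $\cC_{7/10}\subset B_1$. By Lemma \ref{l:source},
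\[
\int\zeta^2Ug\,dy\le Ck^2\iint\sup_\theta(\zeta U)^2\,ds\,dz\le Ck^2\Big(N^2+\int|\nabla(\zeta U)|^2\Big).
\]
Testing \eqref{e:resc} with $\zeta^2U$ and absorbing the last term gives \eqref{e:A1}. Since $|\nabla_x\eta|\le C|x|$, it follows that
\begin{equation}\label{e:w}
-\Delta w=\eta g+f,\qquad\|f\|_{L^2}\le CN'.
\end{equation}

Let $L=3L_*$. Test \eqref{e:w} with $w-\bw$ and use \eqref{e:dual}. This gives $\|q\|\le C(N'+\|\gamma\|)$. We bound $\gamma$ by $Ck^2m$ for $s<L$ and by $Ce^{-2s}$ for $s>L$, and obtain
\begin{equation}\label{e:q}
\|q\|\le C\big(N'+k^2\|\bw\chi_{\{s<L\}}\|\big).
\end{equation}

The mean $\bw$ solves the degenerate equation
\[
\p_s^2\bw+e^{-2s}\Delta_z\bw=-e^{-2s}\big(\overline{\eta g}+\bar f\big).
\]
Put $E(s)=|\p_s\bw|_z^2+k^2|\bw|_z^2$ and $h(s)=e^{-2s}|\nabla_z\bw|_z^2$. Both vanish at $s=0$, and $\int h\,ds\le CN^2$. The equation gives
\begin{align*}
(E-h)'&=2h+2\int\p_s\bw\,\big(k^2\bw-e^{-2s}\,\overline{\eta g}-e^{-2s}\bar f\big)\,dz\\
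&\le(Ck+e^{-2s})(E-h)+Ch+Ck^3|q|_z^2+e^{-2s}|\bar f|_z^2 .
\end{align*}
Since $kL$ is bounded, Gronwall's lemma yields $E\le h+C(N'^2+k^3\|q\|^2)$ on $[0,L]$. Integrating in $s$,
\[
k^2\|\bw\chi_{\{s<L\}}\|^2\le Ck^{-1}\big(N'^2+k^3\|q\|^2\big).
\]
With \eqref{e:q} this gives $\|q\|\le CN'$. Hence $E\le h+CN'^2$ on $[0,L]$, which proves \eqref{e:A2} for $s\le L$.

Next,
\[
\int\eta gw\,dy\le Ck^2\|m\chi_{\{s<L\}}\|^2+Ce^{-L}\|w\|_{L^2}\le Ck^{-1}N'^2 .
\]
Testing \eqref{e:w} with $w$ gives the same bound for $\int|\nabla w|^2$. This proves the first part of \eqref{e:A3}. It also proves \eqref{e:A2} for $s>L$, because $|\bw(s,\cdot)|_z\le C\sqrt s\,\|\nabla w\|_{L^2}$. Finally, $\int|x|\eta|g|\,dy\le Ck^2\iint e^{-s}m\le Ck^2N'$ by \eqref{e:A2}.
\end{proof}

\subsection{A threshold for the excess}

The first proposition below is a sharp quantitative form of the instability of the cross found in \cite{MW}.

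\begin{proposition}[Nondegeneracy]\label{p:lower}
We have $N\ge c\delta$.
\end{proposition}

\begin{proof}
Fix a constant $\ell\ge2$ and suppose that $N'\le e^{-2\ell}\delta$. We show that $\ell\le C$ once $\tau$ is large in terms of $\ell$. This suffices, since $e^{-3L_*}=o(\delta)$.

Let $L=L_*+\ell$ and $\varepsilon=\tau e^{-2L}$, so that $\sqrt\tau N'\le\varepsilon$. Fix a nonzero cutoff $0\le\zeta(z)\le 1$ supported in $\{|z|<1/2\}$. Take $\varphi=\varepsilon\psi(s)\zeta(z)$, where
\[
\psi(s)=\sin\frac{\pi(s-1)}{2(L-1)}\quad\text{on }[1,L],
\]
and $\psi=0$ for $s\le1$, $\psi=1$ for $s\ge L$. Since $\int e^{-2s}\psi^2ds\le Ck^2$,
\begin{equation}\label{e:test}
\int|\nabla\varphi|^2\le2\pi k^2\Big(\frac{L_*}{L-1}\Big)^2\iint_{1<s<L}\varphi^2\,ds\,dz+Ck^2\varepsilon^2 .
\end{equation}

We claim that for $1<s<L$ and $|z|<1/2$,
\begin{equation}\label{e:circle}
a_0e^{-2s}\,\overline{(\varphi-|u|)^+}\ge k^2\varphi^2-Ck^2\varepsilon^2\Big(k+\frac{(\varepsilon+|\bw|)e^{2s}}{\tau}\Big)-Ck^2\varepsilon q .
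\end{equation}
We may assume $\varepsilon+|\bw|\le\tau e^{-2s}/10$, since otherwise the right side is negative. Then $Z+\bw$ runs through $[-\varepsilon,\varepsilon]$ on four arcs, of total measure at most $C\varepsilon e^{2s}/\tau$. On them $|\p_\theta Z|\le(\tau_s+C)e^{-2s}\le(1+Ck)\tau e^{-2s}$. Therefore
\[
\int_0^{2\pi}(\varphi-|Z+\bw|)^+d\theta\ge\frac{4\varphi^2e^{2s}}{(1+Ck)\tau}.
\]
On these arcs we replace $Z+\bw$ by $u$, which differs from it by at most $q$. This gives \eqref{e:circle}.

By \eqref{e:A2}, we have $|\bw|_z\le C\varepsilon$ for $s<L$ and $\iint_{s<L}q\le C\sqrt LN'\le C\varepsilon$. Also $kL\le C$ and $\varepsilon e^{2L}=\tau$. So the error terms in \eqref{e:circle} have integral at most $Ck^2\varepsilon^2$. Since $\omega\le k^2\varepsilon^2$, we conclude from \eqref{e:resc} and \eqref{e:test} that
\[
\Big(1-\frac{L_*^2}{(L-1)^2}\Big)\frac{L-1}2\int\zeta^2dz\le C.
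\]
The left side is at least $c(\ell-1)$.
\end{proof}

From now on we replace $N'$ by $N$ in Proposition \ref{p:neck}.

\begin{proposition}[Harmonic approximation]\label{p:harm}
For every $\sigma>0$ there is $R$ with the following property. If $\tau\ge R$ and $N\ge R\delta$, then some harmonic function $H$ in $B_{1/2}$ satisfies
\[
\int_{B_{1/2}}(U-H)^2+|\nabla_z(U-H)|^2\le\sigma^2N^2 .
\]
\end{proposition}

\begin{proof}
Suppose $N\ge e^{2\ell}\delta$, where $\ell$ is a large constant and $\ell\le L_*/2$. Let $L=L_*-\ell$, so that $e^{-2L}\le CkN$. Put $I=\int|\nabla w|^2$. By \eqref{e:w},
\[
I\le2\pi\iint\gamma m\,ds\,dz+CN^2 .
\]
We use $\|q\|^2\le CI$ and $|\bw(s,\cdot)|_z^2\le sI$. The region $s<1$ contributes at most $Ck^2I$. The region $s>L$ contributes at most $Ce^{-2L}\sqrt{LI}\le kI+CN^2$.

For $1<s<L$ we apply \eqref{e:sharp}. Since $\bw=0$ at $s=0$, the sharp Poincar\'e inequality on $[0,L]$ gives
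\[
2\pi k^2\iint_{s<L}\bw^2\le k^2(2L/\pi)^2I=(L/L_*)^2I .
\]
As $m^2\le(1+k)\bw^2+(1+k^{-1})q^2$, the first two terms of \eqref{e:sharp} contribute at most $((L/L_*)^2+Ck)I$.

For the third term, fix $z$. Then $\eta$ is constant for $s>1$. Let $M(z)=\sup_{s<L}|\bw|$, so that $\int M^2dz\le LI$. Distinguishing the cases $q\ge M$ and $q<M$, we find
\[
m^2\mu\,\chi_{\{\mu\le2\}}\le8q^2+8\min\Big(\frac{M^3e^{2s}}{\eta\tau},\ \eta^2\tau^2e^{-4s}\Big).
\]
The integral of the minimum over $s\in\dR$ is at most $CM^2$. So the third term contributes at most $Ck^2LI\le CkI$.

Altogether $I\le(1-\ell/L_*+Ck)I+CN^2$. For large $\ell$ this gives $kI\le CN^2/\ell$. By Lemma \ref{l:source},
\begin{equation}\label{e:flux}
\|\gamma\|+\int_0^\infty|\gamma(s,\cdot)|_z\,ds\le Ck^2L^{3/2}\sqrt I+Ce^{-2L}\le C\ell^{-1/2}N .
\end{equation}

Let $P=(1-\Delta)^{-1}(\eta g)$ on $\dR^n$. By \eqref{e:dual}, $\|P-\bar P\|_{H^1}\le C\|\gamma\|$. To estimate $\bar P$, let $(\xi,\xi')$ be the variables dual to $(x,z)$. By Minkowski's inequality, the Fourier transform of $\overline{\eta g}$ is bounded by a function of $\xi'$ alone whose $L^2$ norm is at most $C\int|\gamma|_z\,ds$. Moreover
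\[
\int_{\dR^2}\frac{1+|\xi'|^2}{(1+|\xi'|^2+|\xi|^2)^2}\,d\xi=\pi .
\]
Plancherel's theorem and \eqref{e:flux} now give $\|P\|_{L^2}+\|\nabla_zP\|_{L^2}\le C\ell^{-1/2}N$.

In $B_{1/2}$ we have $\Delta(U-P)=-P+O(\omega)$. We take for $H$ the harmonic replacement of $U-P$, and choose $\ell$ large.
\end{proof}

\subsection{Growth and almost monotonicity}

The next result says that the frequency of $U$ is essentially at least two.

\begin{proposition}[Slow growth]\label{p:growth}
For every $\kappa>0$ there is $C_\kappa$ such that, if $\tau\ge C_\kappa$, then $N_j\le C_\kappa e^{\kappa j}N_0$ for all $j\ge0$.
\end{proposition}

\begin{proof}
Let $\delta_j$ be the number \eqref{e:k} for $Z_j$. It is nonincreasing in $j$. Let $\lambda_j\le N_j$ be the norm of the projection of $U_j$ onto the affine functions in $L^2(B_{1/2})$. By Lemmas \ref{l:quad} and \ref{l:cross}, $U_j$ is a harmonic quadratic form plus $O(1)$. Hence $\lambda_j\le C$.

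Fix a large integer $K$. Apply Proposition \ref{p:harm} to $U_j$, with $\sigma$ small in terms of $K$. Split $H$ into its affine part and a remainder which vanishes to second order. We find that $N_j\ge R\delta_j$ implies
\begin{equation}\label{e:cone}
N_{j+K}\le C_2(N_j+\lambda_{j+K}),\qquad\lambda_{j+K}\ge e^K\lambda_j-N_j .
\end{equation}
Here $R$ depends on $K$, but $C_2\ge1$ does not.

Suppose that $N_j\ge R\delta_j$ and $N_{j+K}>2C_2N_j$. Then $N_{j+K}\ge R\delta_{j+K}$, and $\lambda_{j+K}\ge N_{j+K}/(2C_2)$ by \eqref{e:cone}. For large $K$, a second use of \eqref{e:cone} gives $N_{j+2K}\ge\lambda_{j+2K}>2C_2N_{j+K}$. So both assumptions pass from $j$ to $j+K$. By induction $\lambda_{j+iK}\to\infty$, which is impossible.

Thus $N_j\ge R\delta_j$ implies $N_{j+K}\le2C_2N_j$. If $N_j<R\delta_j$, then $N_{j+K}\le e^{CK}R\delta_0\le C_KN_0$ by Proposition \ref{p:lower}. Hence $N_{iK}\le C_K(2C_2)^iN_0$ for all $i$. It remains to choose $K$ with $2C_2\le e^{\kappa K}$.
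\end{proof}

Fix a smooth nonincreasing function $\psi(|y|)$ which is supported in $B_{1/2}$, equals $1$ near $0$, and has $\psi'<0$ on $[e^{-2},e^{-1}]$. With $G=ug$, define the relative Weiss energy
\[
\cW(j)\equiv\int\psi\,\big(|\nabla U_j|^2-2G_j\big)+2\int\frac{\psi'}{|y|}\,U_j^2 .
\]
For each of the two terms in the first integral, \eqref{e:A3} only gives the bound $C\sqrt\tau N_j^2$. The next theorem shows that they cancel.

\begin{theorem}[Almost monotonicity]\label{t:mono}
For all real $j\ge0$,
\[
|\cW(j)|\le CN_j^2,\qquad\cW'(j)=2\int\frac{\psi'}{|y|}(SU_j)^2+O(\tau^{-1/2}N_j^2).
\]
Consequently, if $D_l\equiv\int_{B_1\setminus B_{1/e}}(SU_l)^2$, then for integers $0\le i<j$,
\begin{equation}\label{e:sum}
\sum_{l=i+2}^{j}D_l\le C(N_i^2+N_j^2)+C\tau^{-1/2}\sum_{l=i}^jN_l^2 .
\end{equation}
\end{theorem}

\begin{proof}
It suffices to treat $j=0$. We write $\simeq$ for equality up to $O(\tau^{-1/2}N^2)$. By Proposition \ref{p:lower}, all the terms containing $\omega$ are of this order. Put $\mathbf e=|\nabla U|^2-2G$.

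Let $Y$ be a vector field supported in $B_{1/2}$, with Lipschitz norm at most $C$, and tangent to $\{Z=0\}$. Since $G=a_0(u^+-u\chi_{\{Z>0\}})$, we have $\int gY\cdot\nabla u=-\int G\Div Y$. Multiplying \eqref{e:resc} by $Y\cdot\nabla U$ therefore gives
\begin{equation}\label{e:stress}
\int\big(2\,\p_iU\p_lU\,\p_iY_l-\mathbf e\Div Y\big)\simeq-2\int gY\cdot\nabla Z .
\end{equation}

Let $X=(SZ)\nabla Z/|\nabla Z|^2$. By Lemma \ref{l:cross}(2), $|X|+|\nabla X|\le C/\tau$. Let $\xi$ be either the field $y$ or the field $(x,0)$. Then $(\xi-X)\cdot\nabla Z=2Z$, so $Y=\psi(\xi-X)$ is tangent to $\{Z=0\}$. By \eqref{e:A3}, the contribution of $X$ to the left side of \eqref{e:stress} is $O(\tau^{-1/2}N^2)$. The right side equals $4\int\psi(Ug-G)$, and $\int\psi Ug\simeq\int(\psi|\nabla U|^2+U\nabla\psi\cdot\nabla U)$. Hence
\[
\int\big(2\,\p_iU\p_lU\,\p_i(\psi\xi_l)-\mathbf e\Div(\psi\xi)\big)\simeq\int\big(2\psi|\nabla U|^2+2\psi\mathbf e+4U\nabla\psi\cdot\nabla U\big).
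\]

For $\xi=(x,0)$ this reads
\[
4\int\psi\mathbf e\simeq-2\int\psi|\nabla_zU|^2+2\int(\nabla\psi\cdot\nabla U)(x\cdot\nabla_xU-2U)-\int\mathbf e\;x\cdot\nabla_x\psi .
\]
Since $|\nabla_x\psi|\le C|x|$, the right side is $O(N^2)$ by \eqref{e:A1}. This bounds $\cW$.

For $\xi=y$ it reads
\[
\int\mathbf e\,\big((n+2)\psi+y\cdot\nabla\psi\big)\simeq2\int\frac{\psi'}{|y|}(y\cdot\nabla U)\,SU .
\]
By a change of variables, the left side is the derivative of the first integral in $\cW$. The derivative of the second term of $\cW$ is $-4\int|y|^{-1}\psi'\,U\,SU$. Adding the two gives the formula for $\cW'$. Integrating that formula over $[i,j]$ gives \eqref{e:sum}.
\end{proof}

\section{Singular set of minimizers}\label{s:strat}

\subsection{Quantitative symmetry and quantitative cone-splitting}

For a spine $V$, let $\cY_V$ be the span of $x_1x_2$, $x_1^2-x_2^2$ and the products $x_iz_l$. Let $\Pi_V$ be the orthogonal projection onto $\cY_V$ in $L^2(B_{1/2})$. We denote by $\cN_p(t)$ the infimum of the excess of $v_{p,t}$ over all crosses at $p$.

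\begin{definition}[Quantitative symmetry]
Let $\sigma,c_0\in(0,1)$. The pair $(p,t)$ is \emph{$(\sigma,c_0)$-symmetric} if it has an admissible cross such that
\[
\tau\ge\sigma^{-1},\qquad N\le\sqrt\tau,\qquad N_2\ge c_0N,\qquad\|SU\|_{L^2(B_1)}\le\sigma N,\qquad\|\Pi_VU\|_{L^2(B_{1/2})}\le\sigma N.
\]
\end{definition}

We say that $p_0,\dots,p_{n-2}$ are \emph{$\rho$-independent at scale $t$} if they lie in a ball of radius $e^{-t}/20$ and each $p_i$, $i\ge1$, is at distance at least $\rho e^{-t}$ from the affine span of the preceding points.

\begin{proposition}[Cone-splitting]\label{p:split}
Let $v\in\cP(\Lambda,\alpha)$, and let $p_0,\dots,p_{n-2}\in\Sigma(v)\cap B_1$ be $\rho$-independent at scale $t$.
\begin{enumerate}
\item For every $M$ there is $\sigma'=\sigma'(\rho,M)>0$ such that, if $t\ge1/\sigma'$, then the conditions $|Q_{p_i,t}|\le M$ and $\|Sv_{p_i,t}\|_{L^2(B_1)}\le\sigma'$ cannot hold for all $i$.
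\item There is $N_*=N_*(\rho)\ge1$ such that $|Q_{p_0,t}|\ge N_*$ implies $\cN_{p_0}(t)\le N_*$.
\item For every $c_0$ there is $\sigma=\sigma(\rho,c_0)>0$ such that the pairs $(p_i,t)$ cannot all be $(\sigma,c_0)$-symmetric.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $u=v_{p_0,t}$, $e_i=e^t(p_i-p_0)$ and $S^iF=(y-e_i)\cdot\nabla F-2F$. Then
\begin{equation}\label{e:split}
e_i\cdot\nabla u=S^0u-S^iu .
\end{equation}

(1) Suppose the statement fails along a sequence $\sigma'\to0$. By Lemma \ref{l:quad} we may pass to a $C^1$ limit $u$. It is homogeneous of degree two, and by \eqref{e:split} it is invariant along an $(n-2)$-plane. So $|u|\le C_M|x|^2$ in $\cC_{1/4}$, in suitable coordinates. The limit satisfies the second inequality in \eqref{e:resc} with $\omega=0$.

Take $\varphi=e^{-2L}\psi(s)\zeta(z)$, where $\psi$ rises linearly from $0$ to $1$ on $[2,L]$ and is constant elsewhere. The left side of that inequality is at least $c_Me^{-4L}$, and the right side is at most $Ce^{-4L}/L$. This is absurd for large $L$.

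(2) Since $\nabla u(e_i)=0$, Lemma \ref{l:quad} gives $|\nabla Q_{p_0,t}(e_i)|\le C$. So the trace-free form $Q_{p_0,t}$ has $n-2$ eigenvalues bounded by $C_\rho$. In suitable coordinates it equals $\tau x_1x_2+O(C_\rho)$, with $\tau\ge\tau_1$ if $N_*$ is large. The cross $Z^\tau$ then has excess at most $C_\rho$.

(3) Suppose the statement fails along a sequence $\sigma\to0$. We relabel the points so that the cross at $p_0$ has the largest excess. The symbols $Z,\tau,V,U,N$ refer to this cross. After passing to a subsequence, the vectors $e_1,\dots,e_{n-2}$ converge to linearly independent vectors.

By \eqref{e:A1}, $U/N$ is bounded in $H^1$ away from $V$. By \eqref{e:A2}, $\int_{\cC_{1/2}\cap\{|x|<r\}}U^2\le CrN^2$. So along a subsequence $U/N\to U_\infty$ strongly in $L^2(\cC_{1/2})$. The limit is homogeneous of degree two and satisfies $\Pi_VU_\infty=0$. By \eqref{e:A3}, it is harmonic off $V$.

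Since $N\le\sqrt\tau$, we have $u=\tau x_1x_2+O(\sqrt\tau)$ in $C^1(B_1)$. Write $e_i=(e_i',e_i'')$ in the coordinates $(x,z)$. From $\nabla u(e_i)=0$ we get $|e_i'|\le C\tau^{-1/2}$. Hence \eqref{e:A3} gives
\begin{equation}\label{e:perp}
\|e_i'\cdot\nabla_xU\|_{L^2(\cC_{1/4})}\le C\tau^{-1/4}N .
\end{equation}

Let $Z^i$ be the cross at $p_i$, translated to $e_i$. Let $\nu=(\nu',\nu'')$ be a unit vector parallel to its spine. Both $\nu\cdot\nabla u$ and $\nu''\cdot\nabla_zu$ have norm at most $N$ in $L^2(\cC_{1/4})$. It follows that $|\nu'|\le CN/\tau$. So the two spines make an angle $O(N/\tau)$. The function $S^iZ^i$ is $C$-Lipschitz by Lemma \ref{l:cross}(2), and it is constant in the directions of its own spine. Therefore it equals a function of $x$ plus $O(N/\tau)$.

Now $S^iu=S^iZ^i+o(N)$ in $L^2(\cC_{1/4})$, and
\[
e_i\cdot\nabla u=e_i''\cdot\nabla_zU+e_i'\cdot\nabla_xU+e_i'\cdot\nabla_xZ .
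\]
By \eqref{e:split} and \eqref{e:perp}, we conclude that $\nabla_zU/N=h(x)+o(1)$ in $L^2(\cC_{1/4})$, where $h$ depends on the term of the sequence. Averaging against a bump function $\zeta(z)$ of integral one gives $h=-N^{-1}\int U\nabla\zeta\,dz+o(1)$. This converges strongly.

Thus $\nabla_zU/N\to\nabla_zU_\infty$ strongly in $L^2(\cC_{1/4})$, and $U_\infty=f_\infty(x)+z\cdot h_\infty(x)$ there. The functions $f_\infty$ and $h_\infty$ are harmonic in a punctured disc and homogeneous of degrees two and one. Hence they are polynomials, and $U_\infty\in\cY_V$. Since $\Pi_VU_\infty=0$, we get $U_\infty=0$. As $B_{e^{-2}}\subset\cC_{1/4}$, this gives $N_2/N\to0$, which contradicts $N_2\ge c_0N$.
\end{proof}

\subsection{The number of bad scales}

We first adjust a cross so that $U$ is almost orthogonal to $\cY_V$.

\begin{lemma}\label{l:mod}
Suppose $\cN_p(t)\le N_*$ and $|Q_{p,t}|\ge\tau_0$, where $\tau_0$ is large in terms of $N_*$. Then $(p,t)$ has an admissible cross with
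\[
\tau\ge c\tau_0,\qquad N\le C\cN_p(t),\qquad\|\Pi_VU\|_{L^2(B_{1/2})}\le o(1)N ,
\]
where $o(1)\to0$ as $\tau_0\to\infty$ with $N_*$ fixed. Moreover $\cN_p(t)\ge e^{-C\sqrt t}$.
\end{lemma}

\begin{proof}
A cross of excess at most $CN_*$ satisfies $|Q_{p,t}-\tau x_1x_2|\le CN_*$. Thus $c|Q_{p,t}|\le\tau\le C|Q_{p,t}|\le C_1t$, which determines $C_1$. The lower bound for $\cN_p(t)$ follows from Proposition \ref{p:lower}.

Start with a cross for which $N\le2\cN_p(t)$. We can write
\[
\Pi_VU=\hat\tau\,x_1x_2+\tau\,(\Xi y)\cdot\nabla(x_1x_2),
\]
where $\Xi$ is an antisymmetric matrix and $|\hat\tau|+\tau|\Xi|\le CN$. Let $Z'(y)=Z^{\tau+\hat\tau}(e^{\Xi}y)$. By Lemma \ref{l:cross}(2) and (3), $Z'-Z=\Pi_VU+o(N)$ uniformly in $B_1$.

The spine $V'$ of $Z'$ makes an angle $O(N/\tau)$ with $V$, and $|\nabla u|\le C\tau$. So the derivatives of $u$ along $V'$ have $L^2$ norm at most $CN$, and $Z'$ has excess at most $CN$. This excess is at least $\cN_p(t)\ge N/2$. Finally $\Pi_{V'}-\Pi_V=o(1)$, so $Z'$ has the required properties.
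\end{proof}

\begin{proposition}[Density of bad scales]\label{p:bad}
Let $\rho,\epsilon'\in(0,1)$ and $v\in\cP(\Lambda,\alpha)$. To each $p\in\Sigma(v)\cap B_1$ and each integer $t\ge2$ one can assign one of the labels $1$, $2$, $3$, \emph{bad}, so that the following holds.
\begin{enumerate}
\item[(a)] If $p_0,\dots,p_{n-2}$ are $\rho$-independent at scale $t$ and all pairs $(p_i,t)$ have the same label, then this label is bad.
\item[(b)] For every $p$ and $T$, at most $\epsilon'T+C(\rho,\epsilon')$ scales $t\le T$ are bad.
\end{enumerate}
\end{proposition}

\begin{proof}
The parameters are chosen in the order
\[
N_*(\rho),\quad c_0,\quad\sigma(\rho,c_0),\quad\kappa,\quad K,\quad\tau_0,\quad\sigma'(\rho,C_0\tau_0).
\]
Here $N_*,\sigma,\sigma'$ come from Proposition \ref{p:split}, and $C_0$ from Lemma \ref{l:weiss}. The pair $(p,t)$ receives the first of the following labels that applies:
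\begin{itemize}
\item label $1$, if $t\ge1/\sigma'$, $|Q_{p,t}|\le C_0\tau_0$ and $\|Sv_{p,t}\|_{L^2(B_1)}\le\sigma'$;
\item label $2$, if $|Q_{p,t}|\ge N_*$ and $\cN_p(t)>N_*$;
\item label $3$, if it is $(\sigma,c_0)$-symmetric.
\end{itemize}
All other pairs are bad. Then (a) is Proposition \ref{p:split}.

To prove (b), fix $p$ and $T$. Let $t^*$ be the last integer in $[2,T+K]$ with $|Q_{p,t^*}|\le\tau_0$, and put $t^*=1$ if there is none. By Lemma \ref{l:weiss}, at most $C(\tau_0,\sigma')$ scales $t\le t^*$ are bad. A bad scale $t\in(t^*,T]$ satisfies $\cN_p(t)\le N_*$.

Let $t_1$ be the first scale in $(t^*,T]$ with $\cN_p\le N_*$, and let $t_{i+1}$ be the first such scale with $t_{i+1}\ge t_i+K$. This gives at most $T/K+1$ windows $[t_i,t_i+K)$, and they contain all the remaining bad scales. Either $t_{i+1}=t_i+K$ or $\cN_p(t_i+K)>N_*$. In both cases $\cN_p(t_{i+1})\le\cN_p(t_i+K)$. By telescoping and Lemma \ref{l:mod},
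\begin{equation}\label{e:tele}
\sum_i\log\frac{\cN_p(t_i)}{\cN_p(t_i+K)}\le\log N_*+C\sqrt{T+K}.
\end{equation}

Fix a window $[t,t+K)$, and take the cross given by Lemma \ref{l:mod} at $(p,t)$. Let $\mathcal O$ be the oscillation of $\log N_j$ over $0\le j\le K$. Proposition \ref{p:growth}, applied on $[0,j]$ and on $[j,K]$, gives
\begin{equation}\label{e:osc}
\mathcal O\le\log\frac{N_0}{N_K}+2\kappa K+C_\kappa'\le\log\frac{\cN_p(t)}{\cN_p(t+K)}+2\kappa K+C_\kappa'' .
\end{equation}

\smallskip
{\bf Claim.} The window contains at most $\epsilon'K/4+C_\sigma(1+\mathcal O)$ bad scales, where $C_\sigma$ does not depend on $\kappa$ or $K$.
\smallskip

We may assume $\mathcal O\le K$. We test the symmetry of $(p,t+j)$ with the cross $Z_j$. For large $\tau_0$ its amplitude is at least $\sigma^{-1}+N_j^2$, which gives the first two conditions. The elements of $\cY_V$ are $O(|x|)$, so \eqref{e:green} and \eqref{e:A3} give $\|\p_j\Pi_VU_j\|_{L^2(B_{1/2})}\le CN_j/\tau$. Hence the last condition also holds for all $j\le K$, if $\tau_0$ is large in terms of $K$.

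Each of the numbers $\log(N_{j+2}/N_j)$, $0\le j\le K-2$, is at most $C$, and their sum is at least $-2K$. So $N_{j+2}<c_0N_j$ for at most $1+CK/\log(1/c_0)$ indices $j<K$. We choose $c_0$ so that this is at most $1+\epsilon'K/4$.

It remains to count the indices with $\|SU_j\|_{L^2(B_1)}>\sigma N_j$. We have
\[
\int_{B_1}(SU_j)^2=\sum_{l\ge0}e^{-(n+4)l}D_{j+l}.
\]
For $l\ge1$, \eqref{e:A1} and Proposition \ref{p:growth} with $\kappa=1$ give $D_{j+l}\le CN_{j+l-1}^2\le Ce^{2l}N_j^2$. So there is $l_0=l_0(\sigma)$ such that each index in question satisfies $\sum_{l\le l_0}D_{j+l}\ge\sigma^2N_j^2/2$.

Among these indices choose $j_1<\dots<j_M$ with gaps at least $l_0+2$ and with $M$ maximal. Put $A_i=N_{j_i}^2$. If $\tau^{-1/2}(K+1)e^{2K}\le1$, then \eqref{e:sum} yields
\[
\sigma^2\sum_{i'<i<i''}A_i\le C(A_{i'}+A_{i''})\qquad\text{for all }i'<i''.
\]
Consider the sum of the $A_i$ over an interval centered at the middle index. It grows by a factor $1+c\sigma^2$ each time the interval is extended at both ends. Hence $(1+c\sigma^2)^{M/2-2}\le C\sigma^{-2}e^{2\mathcal O}$. So $M\le C_\sigma(1+\mathcal O)$, which proves the claim.

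By the claim, \eqref{e:tele} and \eqref{e:osc}, the number of bad scales in $(t^*,T]$ is at most
\[
\Big(\frac{\epsilon'}4+2C_\sigma\kappa+\frac{C_\sigma(1+C_\kappa'')}K\Big)(T+K)+C_\sigma\big(\log N_*+C\sqrt{T+K}\big).
\]
We choose $\kappa$ small and then $K$ large, and (b) follows.
\end{proof}

\subsection{Volume estimate}

What remains is the effective covering argument of \cite{CN,CNV}, as used in \cite{JSZ}.

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $d$ be a large integer. Put $\rho=e^{-d}/20$, $\epsilon'=\epsilon/(6d)$, $t_l=2+ld$ and $r_l=e^{-t_l}/20$. Given $l\ge1$, divide $\Sigma(v)\cap B_1$ into at most $4^l$ classes, according to the labels at the scales $t_0,\dots,t_{l-1}$.

Fix a class, and intersect it with a ball of radius $r_i$. Suppose first that the label at $t_i$ is not bad. By Proposition \ref{p:bad}(a), the intersection lies within $r_{i+1}$ of an $(n-3)$-plane. It is then covered by $C_ne^{(n-3)d}$ balls of radius $r_{i+1}$. If the label is bad, it is covered by $C_ne^{nd}$ such balls.

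By Proposition \ref{p:bad}(b), the whole set $\Sigma(v)\cap B_1$ is therefore covered by at most
\[
C(4C_n)^l\,e^{(n-3)dl}\,e^{3d(\epsilon't_l+C(\rho,\epsilon'))}
\]
balls of radius $r_l$. Choose $d$ with $4C_n\le e^{\epsilon d/2}$. This number is then at most $C_\epsilon r_l^{-(n-3)-\epsilon}$, and the theorem follows.
\end{proof}

\section{Singular minimizers}\label{s:examples}

In this section $y\in\dR^3$, $\theta$ is the polar angle, and $P=2y_3^2-y_1^2-y_2^2$. We call a function \emph{symmetric} if it depends only on $y_1^2+y_2^2$ and $|y_3|$. For such a function $F$, the form $\Pi F$ is a multiple of $P$. Solutions of \eqref{e:J} with blow-up $P$ appear in \cite{ASW2}. The new point is that they can be minimizers, which follows from Hardy's inequality.

\begin{lemma}\label{l:hardy}
Suppose that for each $r<r_0$ there are $\theta_1,\theta_2\in[c_1,\pi-c_1]$ such that $|v|\ge Mr^2\min_i|\theta-\theta_i|$ on $\p B_r$. Then every $\varphi\in H^1(\dR^3)$ satisfies
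\[
\int_{B_{r_0}}(|\varphi|-|v|)^+\le\frac{C(c_1)}M\int_{\dR^3}|\nabla\varphi|^2 .
\]
\end{lemma}

\begin{proof}
On the part of a meridian where $c_1/2\le\theta\le\pi-c_1/2$,
\[
\int(|\varphi|-|v|)^+d\theta\le\frac{2\sup\varphi^2}{Mr^2}\le\frac C{Mr^2}\int\big(\varphi^2+(\p_\theta\varphi)^2\big)\,d\theta .
\]
On the polar caps, $(|\varphi|-|v|)^+\le\varphi^2/|v|\le C\varphi^2/(Mr^2)$. Integrate, and use $\int\varphi^2/|y|^2\le4\int|\nabla\varphi|^2$.
\end{proof}

\subsection{The unstable obstacle problem}

\begin{proof}[Proof of Theorem \ref{t:examples}(1)]
Repeat the construction of Lemma \ref{l:cross} among symmetric functions, with $P$ in place of $x_1x_2$ and $(a_0,b_0)=(1,0)$. It gives a solution $v$ of $\Delta v=-\chi_{\{v>0\}}$ in $B_1\subset\dR^3$ such that $v_t=\tau(t)P+O(1)$ in $C^1$ and $\tau(t)\ge M$ for all $t\ge0$. Here $M$ is as large as we wish. The zeros of $P$ on the sphere are simple, so Lemma \ref{l:hardy} applies with a constant $cM$. Also $\Sigma(v)=\{0\}$.

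Extend $v$ to be independent of $n-3$ further variables, and apply Lemma \ref{l:hardy} on each three-dimensional slice. For $\varphi\in H^1_0(B_1)$ we obtain
\begin{align*}
J(v+\varphi)-J(v)&=\int|\nabla\varphi|^2-2\int\big((v+\varphi)^+-v^+-\chi_{\{v>0\}}\varphi\big)\\
&\ge\int|\nabla\varphi|^2-2\int(|\varphi|-|v|)^+\ge\Big(1-\frac CM\Big)\int|\nabla\varphi|^2 .\qedhere
\end{align*}
\end{proof}

\subsection{The composite membrane problem}

\begin{proof}[Proof of Theorem \ref{t:examples}(2)]
\emph{Step 1: the domain.} Let $\varrho=|(y_1,y_2)|$ and $k_j=\sqrt{1-j^2\varepsilon^2}$. With the Bessel function $J_0$, set
\[
u_0=J_0(k_1\varrho)\cos(\varepsilon y_3)-\tfrac12J_0(k_3\varrho)\cos(3\varepsilon y_3),\qquad\text{so that }-\Delta u_0=u_0 .
\]
Put $s=\varepsilon y_3$. As $\varepsilon\to0$, the function $u_0/\cos s$ converges smoothly in $(y_1,y_2,s)$ to $J_0(\varrho)(\frac52-2\cos^2s)$. Fix a small $\varepsilon$. Then the component of $\{u_0>0\}$ containing $0$ is a slightly deformed cylinder, and $u_0$ is its first eigenfunction. In this cylinder $\p_\varrho u_0<0$ for $\varrho>0$.

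On the axis $u_0=\frac52\cos s-2\cos^3s$. This function has a nondegenerate local minimum at $s=0$, and its other critical values are larger. Hence $0$ is the only critical point on the level $\{u_0=u_0(0)\}$, and
\[
u_0-u_0(0)=\bar\tau P-\varkappa|y|^2+O(|y|^3),\qquad2\bar\tau>\varkappa>0 .
\]
Exhaust the cylinder by smooth symmetric domains. Their first eigenfunctions converge uniformly and in $C^\infty_{\rm loc}$. So both properties hold for the normalized first eigenfunction, still called $u_0$, of some smooth symmetric domain $\Omega$. From now on constants may depend on $\Omega$, but not on $\beta$.

\emph{Step 2: a singular critical pair.} For a symmetric $h:\Omega\to[0,1]$, let $u_h$ be the positive normalized first eigenfunction of $-\Delta+\beta h$. Apply Schauder's theorem to the map $h\mapsto H(u_h(0)-u_h)$, where $H$ is a smoothed Heaviside function, and pass to the limit. This gives $u=u_h$, with eigenvalue $\lambda$, such that
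\[
\chi_{\{v<0\}}\le h\le\chi_{\{v\le0\}},\qquad v=u-\vartheta,\qquad\vartheta=u(0).
\]

As $\beta\to0$, both $u-u_0$ and its Laplacian tend to $0$ uniformly. Write $\Pi v_t=\tau(t)P$. Lemma \ref{l:quad}, applied to $u-u_0$ minus its value at $0$, gives for all large $t$
\begin{equation}\label{e:saddle}
v_t=\tau(t)P-\varkappa|y|^2+O(e^{-t})+o_\beta(1)\quad\text{in }C^1(\overline{B_1}).
\end{equation}
For fixed $t_0$ we also have $\tau(t_0)=\bar\tau+O(e^{-t_0})+o_\beta(1)$. By \eqref{e:green},
\[
\tau'(t)\int_{\p B_1}P^2=\beta\vartheta\int_{B_1}P\,\big(1-h(e^{-t}y)\big)\,dy+O(e^{-t}).
\]

Fix $\tau_2\in(\varkappa/2,\bar\tau)$. Take $t_0$ large and then $\beta$ small. As long as $\tau(t)\ge\tau_2$, the last integral is positive by \eqref{e:saddle}. Indeed, it is close to the integral of $P$ over the cone $\{\tau(t)P>\varkappa|y|^2\}\subset\{P>0\}$. Thus $\tau'\ge-Ce^{-t}$, and by continuity $\tau(t)\ge\tau_2$ for all $t\ge t_0$.

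It follows that $\{v=0\}$ is a double cone near $0$, and that Lemma \ref{l:hardy} applies in $B_{e^{-t_0}}$ with constants independent of $\beta$. Outside this ball, $v$ is $C^1$-close to a function with a regular zero set. The one-dimensional argument of Lemma \ref{l:hardy} applies there along transversal segments. Hence $\{v=0\}$ is null, $h=\chi_D$ with $D=\{u\le\vartheta\}$, and
\begin{equation}\label{e:globalhardy}
\int_\Omega(|\varphi|-|v|)^+\le C\int_\Omega|\nabla\varphi|^2,\qquad\varphi\in H_0^1(\Omega).
\end{equation}

\emph{Step 3: optimality.} Let $A=|D|$ and $|D'|=A$. Normalize the positive first eigenfunction of $-\Delta+\beta\chi_{D'}$ as $w=u+\varphi$, with $\varphi\perp u$ in $L^2$. For small $\beta$, the spectral gap gives $E_D(\varphi)\ge c\int|\nabla\varphi|^2$.

The last integrand in \eqref{e:ED} can be negative only where $w-\vartheta$ and $v$ have opposite signs. There,
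\[
|w^2-\vartheta^2|\le(|\varphi|-|v|)^+(2\vartheta+|\varphi|)\le2\vartheta(|\varphi|-|v|)^++\varphi^2 .
\]
By \eqref{e:ED} and \eqref{e:globalhardy}, $E_{D'}(w)\ge(c-C\beta)\int|\nabla\varphi|^2$. So for small $\beta$, the first eigenvalue for $D'$ is at least $\lambda$. Equality forces $w=u$, and then $D'=D$ up to a null set.
\end{proof}

\begin{thebibliography}{CGIKO}

\bibitem[ASW1]{ASW1} J. Andersson, H. Shahgholian and G. S. Weiss, \emph{Uniform regularity close to cross singularities in an unstable free boundary problem}, Comm. Math. Phys. \textbf{296} (2010).

\bibitem[ASW2]{ASW2} J. Andersson, H. Shahgholian and G. S. Weiss, \emph{On the singularities of a free boundary through Fourier expansion}, Invent. Math. \textbf{187} (2012).

\bibitem[AW]{AW} J. Andersson and G. S. Weiss, \emph{Cross-shaped and degenerate singularities in an unstable elliptic free boundary problem}, J. Differential Equations \textbf{228} (2006).

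\bibitem[BC]{BC} A. L. Bertozzi and P. Constantin, \emph{Global regularity for vortex patches}, Comm. Math. Phys. \textbf{152} (1993).

\bibitem[Bl]{Blank} I. Blank, \emph{Eliminating mixed asymptotics in obstacle type free boundary problems}, Comm. Partial Differential Equations \textbf{29} (2004).

\bibitem[CS]{CS} L. Caffarelli and L. Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations \textbf{32} (2007).

\bibitem[CGIKO]{CGIKO} S. Chanillo, D. Grieser, M. Imai, K. Kurata and I. Ohnishi, \emph{Symmetry breaking and other phenomena in the optimization of eigenvalues for composite membranes}, Comm. Math. Phys. \textbf{214} (2000).

\bibitem[CGK]{CGK} S. Chanillo, D. Grieser and K. Kurata, \emph{The free boundary problem in the optimization of composite membranes}, Contemp. Math. \textbf{268} (2000).

\bibitem[CK]{CK} S. Chanillo and C. E. Kenig, \emph{Weak uniqueness and partial regularity for the composite membrane problem}, J. Eur. Math. Soc. \textbf{10} (2008).

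\bibitem[CKT]{CKT} S. Chanillo, C. E. Kenig and T. To, \emph{Regularity of the minimizers in the composite membrane problem in $\dR^2$}, J. Funct. Anal. \textbf{255} (2008).

\bibitem[CN]{CN} J. Cheeger and A. Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. \textbf{191} (2013).

\bibitem[CNV]{CNV} J. Cheeger, A. Naber and D. Valtorta, \emph{Critical sets of elliptic equations}, Comm. Pure Appl. Math. \textbf{68} (2015).

\bibitem[CHW]{CHW} H. Chen, D. Hauer and T. Weth, \emph{An extension problem for the logarithmic Laplacian}, arXiv preprint (2023).

\bibitem[FS]{FS} A. Figalli and J. Serra, \emph{On the fine structure of the free boundary for the classical obstacle problem}, Invent. Math. \textbf{215} (2019).

\bibitem[JSZ]{JSZ} X. Jiang, Y. Sire and R. Zhang, \emph{The singular sets of degenerate and nonlocal elliptic equations on Poincar\'e-Einstein manifolds}, arXiv preprint (2023).

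\bibitem[MW]{MW} R. Monneau and G. S. Weiss, \emph{An unstable elliptic free boundary problem arising in solid combustion}, Duke Math. J. \textbf{136} (2007).

\bibitem[Sh]{Sh} H. Shahgholian, \emph{The singular set for the composite membrane problem}, Comm. Math. Phys. \textbf{271} (2007).

\end{thebibliography}

\end{document}
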